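\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
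\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\title{Rationality of simple affine and Virasoro vertex algebras
over fields of prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\BF$ be an algebraically closed field of characteristic $p>2$.
We prove that the simple affine vertex algebra $L_{\hat\fg}(\ell,0)$ is
rational for every simple restricted Lie algebra $\fg$ with a nondegenerate
invariant form and every level $\ell$, and that the simple Virasoro vertex
algebra $L_{\Vir}(c,0)$ is rational for every central charge $c$, provided
only that these data are defined over a finite subfield of $\BF$.
We also prove that the simple quotient of the reduction of a strongly rational
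vertex operator algebra is rational at almost all primes.
These results come from a general criterion, which reduces rationality to a
condition on the vacuum module in low degrees.
The main step is to attach $p$-adic conformal weights to the irreducible
modules and to show that they are always nonnegative rational numbers.
\end{abstract}

\section{Introduction}

A vertex algebra is called rational if its $\BN$-graded modules are completely
reducible. Over $\BC$, the basic examples are the lattice vertex operator
algebras, the simple affine vertex algebras of positive integral level, and
the Virasoro minimal models (see \cite{D,FZ,W}). At other nonzero levels and
at other central charges rationality fails.

Over a field of prime characteristic $p$, most of what is known concerns
irreducible modules. Dong and Ren \cite{DR1} extended Zhu's theory to arbitrary
fields. Jiao, Li and Mu \cite{JLM} showed that the simple vertex algebras
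$L_{\hat\fg}(\ell,0)$ and $L_{\Vir}(c,0)$ are always $C_2$-cofinite and have
finitely many irreducible $\BN$-graded modules. Mu and Zhao \cite{MZ}
identified the level-one algebras of type ADE with lattice vertex algebras or
their simple quotients (see also \cite{GL}), and classified their irreducible
modules in most cases. Rationality has been established for few examples, among
them the simple Heisenberg vertex algebras \cite{LM1} and $L_{\Vir}(\frac12,0)$
for $p\ne2,7$ \cite{DR2}.

The difficulty is that $L(0)$ detects degrees only modulo $p$, so that singular
vectors can no longer be excluded by comparing eigenvalues. New singular vectors
do occur. Lai \cite{La} found many integrable modules of higher level that
become reducible modulo $p$. Griffin \cite{G1} showed that the restricted
Virasoro vertex algebra is neither simple nor rational, although it is
$C_2$-cofinite and has a semisimple Zhu algebra. He asked whether the
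rationality criterion of McRae \cite{Mc1} for simple vertex operator algebras
over $\BC$ holds in prime characteristic.

Let $\BF$ be an algebraically closed field of characteristic $p>2$, and let
$\overline{\BF}_p$ be the algebraic closure of its prime field. Let $\fg$ be a
finite-dimensional simple restricted Lie algebra with a nondegenerate symmetric
invariant form, both defined over $\overline{\BF}_p$. We prove that
\begin{equation}\label{eq:main}
L_{\hat\fg}(\ell,0)\text{ and }L_{\Vir}(c,0)\text{ are rational for all }
\ell,c\in\overline{\BF}_p
\end{equation}
(see Theorems \ref{th:affine} and \ref{th:vir}). There is no bound on $p$ in
terms of $\fg$ or $\ell$, and the critical level is included.
We also prove that, for a finitely generated integral form of any strongly
rational vertex operator algebra, the simple quotient of the reduction is
rational at almost all primes (see Theorem \ref{th:reduction}).

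All three results are cases of one theorem. We work with simple self-dual
$C_2$-cofinite vertex algebras $V$ subject to some mild further conditions, and
call them strongly finite (see Definition \ref{def:sf}). We show that such a $V$
is rational if and only if every exact sequence
\begin{equation}\label{eq:vac}
0\to Z[d]\to E\to V\to0,
\end{equation}
in which $Z[d]$ is an irreducible graded module of lowest degree $d\ge0$, splits
(see Theorem \ref{th:criterion}). If $V$ is generated in degrees at most $D$,
only the values $d<D$ have to be examined.

The proof has three steps. First, we attach to each irreducible module $M$ a
conformal weight $h_M\in\BZ_p$, and show that a nonsplit sequence \eqref{eq:vac}
with $d\in\BZ$ has $d=h_Z$ (see Proposition \ref{prop:pure}). This uses Zhu's
trace identities \cite{Z} on the Tate curve and a theorem of Igusa \cite{I}.
Second, we show that
\begin{equation}
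h_M\in\BQ\quad\text{and}\quad h_M\ge0
\end{equation}
(see Theorem \ref{th:positive}). The first assertion adapts the determinant
argument of Vafa \cite{V}. The second is false over $\BC$ for nonunitary minimal
models. It comes from the Frobenius periodicity of stratified bundles over
finite fields (cf.\ \cite{EM}). Third, we show that a nonsplit extension of
irreducible modules would give $n!$ independent conformal blocks in a space of
dimension at most exponential in $n$. The idea of this count is due to Etingof
and Penneys \cite{EP}, who used it to prove rigidity in braided categories (see
also \cite{Mc2}). We have no braided structure on modules at our disposal, so we
carry out the count directly on coinvariants. For the general theory of
coinvariants in prime characteristic, see \cite{G2}.

Section \ref{sec:2} contains the definitions and the facts on coinvariants that
we need. Conformal weights are constructed in Section \ref{sec:3}, and their
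nonnegativity is proved in Section \ref{sec:4}. Section \ref{sec:5} gives the
rationality criterion, and Section \ref{sec:6} gives the applications.

Throughout, $\BN$ is the set of nonnegative integers, $\BZ_p$ is the ring of
$p$-adic integers, and $\partial^{(j)}$ is the $j$th Hasse derivative. For
$\alpha\in\BZ_p$ we set $(1+x)^\alpha=\sum_j\binom{\alpha}{j}x^j\in\BF[[x]]$.

\section{Strongly finite vertex algebras and their coinvariants}\label{sec:2}

This section introduces the vertex algebras to be studied. We then describe
coinvariants on the projective line and their behavior when two points collide.

\subsection{Definitions and spanning sets}

Our conventions are those of \cite{JLM}. Thus $e^{x\D}v=Y(v,x)\1$, the space
$C_2(V)$ is spanned by the $u_{-n}v$ with $n\ge2$, the mode $v_n$ has degree
$\deg v-n-1$, and $\Omega(W)$ consists of the vectors killed by all modes of
negative degree. A \emph{graded module} is a $\BZ$-graded module whose degrees
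are bounded below, and homomorphisms of graded modules preserve degrees. We set
$W[d]_{(n)}=W_{(n-d)}$, $W_{\le n}=\bigoplus_{m\le n}W_{(m)}$ and
$\overline W=\prod_nW_{(n)}$. The subspace $C_1(W)$ is spanned by the $v_{-1}w$
with $\deg v>0$. We call $V$ \emph{rational} if every graded module is a direct
sum of irreducible graded submodules.

By an \emph{irreducible module} we mean an irreducible graded module $M$ of
lowest degree $0$. Then $\Omega(M)=M_{(0)}$, the module $M$ is also simple
without its grading, and it is determined by the module $M_{(0)}$ over the Zhu
algebra $A(V)$ (see \cite{DR1}). A vector $w$ is \emph{vacuum-like} if $v_nw=0$
for all $v\in V$ and $n\ge0$. By the iterate formula, it suffices to check this
for generators $v$ of $V$, and then $v\mapsto v_{-1}w$ is a module homomorphism.

We use the Jacobi identity for an operator $\CY$ in the following equivalent
form: for all $v$ and $m$, and for $N$ large,
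\begin{equation}\label{eq:jacobi}
\begin{split}
(t-z)^NY(v,t)\CY(m,z)&=(t-z)^N\CY(m,z)Y(v,t),\\
\big((t-z)^NY(v,t)\CY(m,z)\big)\big|_{t=z+x}&=x^N\CY(Y(v,x)m,z).
\end{split}
\end{equation}

Let $\CG$ be the group scheme of power series $\rho(t)=a_1t+a_2t^2+\cdots$ with
$a_1$ invertible, under composition. Let $B$ be the subgroup of series
$at/(1-yt)$. Set $\rho_x(t)=\rho(x+t)-\rho(x)$. The following definition is
modeled on Huang's change of variable formula (see \cite{H,FBZ}).

\begin{definition}
An $\BN$-graded vertex algebra $\tV$ is \emph{quasi-conformal} if it carries a
rational representation $R$ of $\CG$ that fixes $\1$, with $R(at)=a^{\deg}$ and
\begin{equation}\label{eq:huang}
R(\rho)Y(v,x)R(\rho)^{-1}=Y(R(\rho_x)v,\rho(x)).
\end{equation}
\end{definition}

Write $R(t/(1-yt))=e^{yL_1}=\sum_ny^nL_1^{(n)}$. Applying \eqref{eq:huang} to
$\1$ gives $R(\rho)e^{x\D}=e^{\rho(x)\D}R(\rho_x)$, so $\tV$ is an
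$\mathcal H$-module vertex algebra in the sense of \cite{LM2}. If
$\tV_{(0)}=\BF\1$, then $\tV$ has a unique maximal graded submodule $J$, and $J$
is an ideal (see \cite[Lemma 2.7]{JLM}).

\begin{definition}\label{def:sf}
A vertex algebra $V$ over $\BF$ is \emph{strongly finite} if $V=\tV/J$ for a
quasi-conformal vertex algebra $\tV$ such that:
\begin{enumerate}[(i)]
\item $\tV_{(0)}=\BF\1$, and $L_1^{(n)}\tV_{(n)}=0$ for $n\ge1$;
\item the algebra $\tV/C_2(\tV)$ is finitely generated, and
$\dim V/C_2(V)<\infty$;
\item $\tV$ and $R$ are defined over a finite subfield of $\BF$.
\end{enumerate}
\end{definition}

Until the end of Section \ref{sec:5}, $V$ is strongly finite. By (i) and the main
result of \cite{LM2}, $\tV$ has a symmetric invariant bilinear form with
$(\1,\1)=1$. Its radical is $J$, which is therefore $B$-stable. We do not assume
that $J$ is $\CG$-stable. A graded module $W$ with finite-dimensional homogeneous
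subspaces has a contragredient module $W'$, and $V'\cong V$. (The construction in
\cite{FHL,LM2} uses the operators $L_1^{(n)}$ only on $V$.)

Suppose that $R(\rho)$ and $R(\rho_x)$ preserve $J$. For a $V$-module $W$, the
operators $Y^\rho(v,x)=Y(R(\rho_x)v,\rho(x))$ define a new module $W^\rho$.
Indeed, $\rho(t)-\rho(z)$ is $t-z$ times a unit and $(\rho_z)_x=\rho_{z+x}$, so
\begin{equation}\label{eq:twist}
\begin{split}
\big((t-z)^NY^\rho(v,t)Y^\rho(m,z)\big)\big|_{t=z+x}
&=x^NY\big(Y(R(\rho_{z+x})v,\rho_z(x))R(\rho_z)m,\rho(z)\big)\\
&=x^NY\big(R(\rho_z)Y(v,x)m,\rho(z)\big).
\end{split}
\end{equation}

Fix homogeneous vectors $a^1,\ldots,a^s\in\tV$ of positive degree that generate
$\tV/C_2(\tV)$, and let $D$ be the largest of their degrees. The next proof uses
the filtration of \cite{GN}.

\begin{lemma}\label{lem:span}
There is a constant $\kappa$ such that the following hold.
\begin{enumerate}[(i)]
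\item $C_2(\tV)$ is spanned by the vectors $a^i_{-n}v$ with $n\ge2$.
\item $V_{(n)}$ is spanned by monomials $a^{i_1}_{-n_1}\cdots a^{i_k}_{-n_k}\1$
with $n_j\ge1$ and $k\le\kappa\sqrt n$, and $\dim V_{\le n}\le e^{\kappa\sqrt n}$.
\item If a graded $V$-module $W$ is generated by a vector $u\in\Omega(W)$ of
degree $0$, then $W$ is $C_1$-cofinite and
$\dim W_{\le n}\le\kappa\dim V_{\le n}$.
\end{enumerate}
In particular, $\dim A(V)<\infty$, and $V$ has finitely many irreducible modules.
\end{lemma}

\begin{proof}
Let $W$ be as in (iii), or let $W=\tV$ and $u=\1$. Let $G_dW$ be the span of the
vectors $v^1_{n_1}\cdots v^k_{n_k}u$ with $\sum_j\deg v^j\le d$. A mode $v_n$
induces an operator $\bar v_n$ on $\gr W$ that raises the filtration degree by
$\deg v$. By the commutator formula these operators generate a commutative
algebra $\mathcal A$, so $\bar v_n=0$ whenever $v_nu=0$. By the iterate formula,
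$v\mapsto\bar Y(v,x)\in\mathcal A((x))$ vanishes on $C_2$ and is an algebra
homomorphism on the quotient by $C_2$. Hence $\mathcal A$ is generated by the
$\bar a^i_n$ with $n<\deg a^i$.

It follows that $G_d\tV$ is spanned by monomials
$a^{i_1}_{-n_1}\cdots a^{i_k}_{-n_k}\1$ with $n_1\ge\cdots\ge n_k\ge1$ and
$\sum_j\deg a^{i_j}\le d$. A vector of degree $d$ in $C_2(\tV)$ lies in
$G_{d-1}\tV$, so it involves only monomials with $n_1\ge2$. This proves (i).

Choose $r$ with $(a^i)^{p^r}=0$ in $V/C_2(V)$ for all $i$. For a $V$-module $W$
we get $\bar Y(a^i,x)^{p^r}=0$, that is, $(\bar a^i_n)^{p^r}=0$ for all $n$. So
$W$ is spanned by ordered monomials in which each factor occurs fewer than $p^r$
times. This gives the $C_1$-cofiniteness of $W$ and, with the usual bound for the
number of $s$-colored partitions, it gives (ii).

Let $\mathfrak n\subset\mathcal A$ be the ideal generated by the finitely many
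nilpotent elements $\bar a^i_n$ with $0\le n<\deg a^i$. The modes of a vector in
$G_dV$ raise the filtration of $W$ by at most $d$. Hence every relation among the
$\bar a^i_{-1-j}$ in $\gr V$ is satisfied by the series
$\partial^{(j)}\bar Y(a^i,x)$ on $\gr W$. Reducing modulo $\mathfrak n$ and
setting $x=0$, we see that $\mathcal A/\mathfrak n$ is a graded quotient of
$\gr V$. Now $\mathcal A$ has a filtration of bounded length whose quotients are
cyclic $\mathcal A/\mathfrak n$-modules generated in nonnegative degrees. This
proves (iii). Finally, $A(V)$ is the degree zero part of a module as in (iii)
(see \cite{DR1}).
\end{proof}

\subsection{Coinvariants on the projective line}

Let $K$ be a field containing $\BF$. A \emph{coordinate} on $\BP^1_K$ is a
generator of its function field. If $t$ and $\gamma(t)$ are coordinates, then
$\gamma_t\in B$. The transition functions $R(\gamma_t)$ define a bundle
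$\mathcal V$ with fiber $V$, which each coordinate trivializes away from its
pole. By a \emph{section} we mean a rational section of
$\mathcal V\otimes\Omega^1_{\BP^1}$.

To \emph{place} a module $W$ at a coordinate $t$ is to let the section
$v\otimes f(t)\,dt$ act on $K\otimes W$ by $\Res_xf(x)Y(v,x)$. The zero of $t$ is
then called a marked point. Placing $W$ at $\rho(t)$, where $\rho\in B(K)$, is
the same as placing $W^\rho$ at $t$. If $W_1,\ldots,W_n$ are placed at distinct
marked points, then $\CC(W_1,\ldots,W_n)$ denotes the quotient of
$K\otimes W_1\otimes\cdots\otimes W_n$ by the action of the sections that are
regular away from these points. A \emph{block} is a linear functional on this
quotient.

We use three standard consequences of the Jacobi identity (cf.\ \cite{FBZ}).
Blocks for two modules at $(t,1/t)$ are invariant pairings. The function
$\langle Y(v,1)w,w'\rangle$ is a block for $(V,W,W')$ at $(t-1,t,1/t)$. The
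rational function $(Y(v^1,y_1)\cdots Y(v^n,y_n)\1,v)$ is a block for $n+1$ copies
of $V$ at $(t-y_1,\ldots,t-y_n,1/t)$.

\begin{lemma}\label{lem:finite}
If $W_i=U_i+C_1(W_i)$ for graded subspaces $U_i$, then $\CC(W_1,\ldots,W_n)$ is
spanned by the image of $U_1\otimes\cdots\otimes U_n$.
\end{lemma}

\begin{proof}
Let $v\in V_{(d)}$ with $d\ge1$, and let $W_i$ be placed at $t$. In the
coordinate $t'=1/t$, the section $v\otimes t^{-1}dt$ is
\begin{equation}\label{eq:section}
(-1)^{d+1}\sum_{j=0}^{d}L_1^{(j)}v\otimes(t')^{2d-j-1}dt'.
\end{equation}
So its only pole is at $t=0$. It acts as $v_{-1}$ on $W_i$, and by operators of
degree less than $d$ on the other modules. The claim follows by induction on the
total degree.
\end{proof}

Let $X_1$ and $X_0$ be $C_1$-cofinite graded modules, placed at $t-1$ and $t$.
For $f\in\BF[t,t^{-1},(t-1)^{-1}]$, let $v(f)$ denote the action of
$v\otimes f\,dt$ on $X_1\otimes X_0$, and let $f=\sum_nf_nt^n$ be the expansion
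at infinity. We say that $v(f)$ has \emph{order at least $e$} if $f_n=0$ for
$n>\deg v-1-e$. Let $F^d\subset X_1\otimes X_0$ be spanned by the images of all
products of such operators with total order at least $d$. Thus
$F^d=X_1\otimes X_0$ for $d\le0$. Following the construction of Kazhdan and
Lusztig \cite{KL}, set
\begin{equation*}
T(X_1,X_0)=\bigoplus_{d\in\BN}(X_1\otimes X_0)/F^{d+1},\qquad
\widehat T(X_1,X_0)=\varprojlim_d\,(X_1\otimes X_0)/F^{d}.
\end{equation*}
On both spaces we let $v_n$ act by $v(t^n)$.

For a graded module $W$, an \emph{intertwining map} is a linear map
$\Psi:X_1\otimes X_0\to\overline W$ with $\Psi\circ v(f)=\sum_nf_nv_n\circ\Psi$
for all $v$ and $f$. If $W$ has finite-dimensional homogeneous subspaces, this is
the same as a block for $(X_1,X_0,W')$ at $(t-1,t,1/t)$.

\begin{lemma}\label{lem:T}
$T(X_1,X_0)$ is an $\BN$-graded $V$-module with finite-dimensional homogeneous
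subspaces. For an $\BN$-graded module $W$, homomorphisms $r:T(X_1,X_0)\to W$
correspond to intertwining maps $\Psi$ by $\Psi(w)_{(d)}=r(w+F^{d+1})$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a functional on some $(X_1\otimes X_0)/F^{d+1}$, let
$w=w_1\otimes w_0$, and write $Y(v,x)=\sum_nv(t^n)x^{-n-1}$. For $n\in\BZ$, let
$J_n$ be the result of applying
\begin{multline*}
(x_1-x_2)^nY(u,x_1)Y(v,x_2)-(-x_2+x_1)^nY(v,x_2)Y(u,x_1)\\
-\sum_{j\ge0}Y(u_{n+j}v,x_2)\,\partial_{x_2}^{(j)}x_1^{-1}\delta(x_2/x_1)
\end{multline*}
to $w$ and then applying $\lambda$. This is well defined because
$\lambda\circ Y(u,x)$ involves only finitely many positive powers of $x$. The
commutator formula holds on each tensor factor, so $J_n=0$ for $n\ge0$. For $k$
large, $(x-1)^kY(v,x)$ acts on $w_1\otimes X_0$ through $X_0$ alone. Hence
$(x_1-1)^k(x_2-1)^kJ_n=0$ for $k$ large. If $J_{n+1}=(x_1-x_2)J_n$ vanishes, then
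$J_n=g(x_2)x_1^{-1}\delta(x_2/x_1)$ with $g=\Res_{x_1}J_n\in\BF((x_2^{-1}))$.
Then $(x_2-1)^{2k}g=0$, so $g=0$. The Jacobi identity follows by descending
induction on $n$.

By induction on the degree, $X_1\otimes X_0$ is generated from a
finite-dimensional subspace by the operators $v(t^{-1})$ and $v((t-1)^{-1})$ with
$\deg v\ge1$. These have order at least $\deg v$, so each $F^d$ has finite
codimension. The last assertion holds because $v(f)=\sum_nf_nv(t^n)$ modulo each
$F^d$, and because an intertwining map sends $F^d$ into $\prod_{n\ge d}W_{(n)}$.
\end{proof}

We now let two points collide. Let $\bW$ be a tensor product of $C_1$-cofinite
graded modules placed at coordinates over $K$. Assume that $t=\infty$ is one of
their marked points and that $t=0$ is not. Over $K((x))$, place $X_1$ at $t-x$
and $X_0$ at $t$. For homogeneous $w\in X_1\otimes X_0$ and for $\bw\in\bW$, set
\begin{equation*}
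[w\,|\,\bw]=x^{\deg w}[w\otimes\bw]\in\CC(X_1,X_0,\bW),
\end{equation*}
and extend linearly. Let $\Lambda$ be the $K[[x]]$-span of these elements. The
section $v\otimes x^{\deg v-1}f(t/x)\,dt$ gives the relation
\begin{equation}\label{eq:rel1}
[v(f)w\,|\,\bw]=-\sum_nf_nx^{\deg v-n-1}[w\,|\,(v\otimes t^ndt)\bw].
\end{equation}
A section $\eta=v\otimes g\,dt$ over $K$, with poles only at $0$ and at the
marked points of $\bW$, and with expansion $g=\sum_ng_nt^n$ at $0$, gives
\begin{equation}\label{eq:rel2}
[w\,|\,\eta\bw]=-\sum_ng_nx^{n+1-\deg v}[v(t^n)w\,|\,\bw].
\end{equation}
Both sums converge $x$-adically in a subspace of bounded degree. By partial
fractions, they span all the relations of $\CC(X_1,X_0,\bW)$. In the next lemma,
$\CC(V,\bW)$ is formed over $K((x))$ with $V$ placed at $t$.

\begin{lemma}\label{lem:collide}
\begin{enumerate}[(i)]
\item $\Lambda$ is finitely generated over $K[[x]]$, and
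$[F^d\,|\,\bW]\subset x^d\Lambda$. Hence $[w\,|\,\bw]$ is defined for
$w\in\widehat T(X_1,X_0)$.
\item An intertwining map $\Psi:X_1\otimes X_0\to\overline V$ gives a linear map
\[
\Phi:\CC(X_1,X_0,\bW)\to\CC(V,\bW),\qquad
[w\,|\,\bw]\mapsto\sum_nx^n[\Psi(w)_{(n)}\otimes\bw].
\]
\item A linear map $\xi:V\to\widehat T(X_1,X_0)$ that commutes with all modes
gives a linear map
\[
\Xi:\CC(V,\bW)\to\CC(X_1,X_0,\bW),\qquad
[v\otimes\bw]\mapsto x^{-\deg v}[\xi(v)\,|\,\bw].
\]
\end{enumerate}
Both constructions are natural in all the modules, and $\Psi\xi=1$ implies
$\Phi\Xi=1$.
\end{lemma}

\begin{proof}
The inclusion in (i) follows from \eqref{eq:rel1}. For finite generation, we show
that an element $[w\,|\,\bw]$ with a tensor factor $v_{-1}m$, where $\deg v\ge1$,
is a $K[[x]]$-combination of elements of smaller total degree. If the factor lies
in $X_1$ or $X_0$, use \eqref{eq:rel1} with $f=(t-1)^{-1}$ or $f=t^{-1}$.
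Otherwise, let $t'$ be a coordinate with its zero at the marked point of this
factor and its pole at $t=0$. The section $v\otimes dt'/t'$ acts on the factor as
a nonzero multiple of $v_{-1}$ plus operators of smaller degree. By
\eqref{eq:section}, its expansion at $t=0$ involves only terms $u\otimes t^ndt$
with $n\ge\deg u$. So no negative power of $x$ occurs in \eqref{eq:rel2}, which
is the required reduction.

The map in (ii) respects \eqref{eq:rel1} and \eqref{eq:rel2}, because $\Psi$ is
an intertwining map and $v\otimes t^ndt$ and $\eta$ give relations in
$\CC(V,\bW)$. The map in (iii) is well defined by \eqref{eq:rel2}, which extends
to $\widehat T(X_1,X_0)$ by continuity. The last sentence is clear from the
formulas.
\end{proof}

\section{Conformal weights of irreducible modules}\label{sec:3}

In this section we attach a $p$-adic integer $h_M$ to each irreducible module
$M$. We show that these numbers control extensions and intertwining operators, as
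the lowest eigenvalues of $L(0)$ do over $\BC$.

\subsection{Finite length}

\begin{proposition}\label{prop:length}
A graded $V$-module $W$ generated by a homogeneous vector of $\Omega(W)$ has
finite length.
\end{proposition}

\begin{proof}
Set $\kappa'=2D\kappa$. We claim that every irreducible module $M$ satisfies
\begin{equation}\label{eq:lower}
\dim V_{\le n}\le\dim M_{\le n+\kappa'\sqrt n}.
\end{equation}
Choose $u\in M_{(0)}$ and $u'\in M'_{(0)}$ with $\langle u,u'\rangle=1$. Let
$0\ne v\in V_{\le n}$, and let $d$ be the largest degree occurring in $v$. By
Lemma \ref{lem:span}(ii), $v$ pairs nontrivially with a monomial of degree $d$
having $k\le\kappa\sqrt n$ factors. Taking adjoints, we find modes
$b^1_{j_1},\ldots,b^k_{j_k}$ whose product sends $v$ to a nonzero multiple of
$\1$. Here $1\le\deg b^l\le D$, and the modes have negative degrees with sum $-d$.

Consider the block $\langle Y(\cdot,1)\cdot,\cdot\rangle$ for $(V,M,M')$ and the
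sections $\eta_l=b^l\otimes(t-1)^{j_l}t^{-j_l-1}dt$. On $V$, the section $\eta_l$
acts as $b^l_{j_l}$ plus operators of smaller degree. So $\eta_1\cdots\eta_kv$ is
a nonzero multiple of $\1$. Each $\eta_l$ kills $u'$, and it raises degrees in
$M$ by at most $2D-\deg b^l_{j_l}$. Hence $\langle Y(v,1)m,u'\rangle\ne0$ for
$m=\eta_k\cdots\eta_1u\in M_{\le d+2Dk}$. Thus $V_{\le n}$ embeds in the dual of
$M_{\le n+\kappa'\sqrt n}$, which proves \eqref{eq:lower}.

Set $\nu(r)=\dim V_{\le r^2}$. Suppose that $W$ has a graded filtration with $l$
nonzero quotients. Each of them has an irreducible subquotient. So
\eqref{eq:lower} and Lemma \ref{lem:span}(iii) give
$l\,\nu(r)\le\kappa\,\nu(r+\kappa')$ for all large $r$. Since
$\nu(r)\le e^{\kappa r}$, iterating this inequality gives
$l\le\kappa e^{\kappa\kappa'}$.
\end{proof}

\subsection{Coordinate changes coming from the Tate curve}

For a power $Q$ of $p$, set
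\begin{equation*}
\tau_Q(t)=(1+t)^{1+Q}-1=t+t^Q+t^{Q+1}.
\end{equation*}
We shall use Igusa's theorem in the following form (see \cite{I} and
\cite[Theorem 4.3]{K}). Let $K$ be a finitely generated extension field of $\BF$,
and consider an elliptic curve over $K$ whose $j$-invariant is not in $\BF$. The
isomorphisms from its formal group to the formal multiplicative group are defined
over a separable closure of $K$ and form a $\BZ_p^\times$-torsor. Then the Galois
group of $K$ acts on them through an open subgroup of $\BZ_p^\times$.

\begin{proposition}\label{prop:tate}
For all sufficiently large $Q$, we have $R(\tau_Q)J=J$.
\end{proposition}

\begin{proof}
For $v\in\tV$, set $\psi(v)=\tr_VY(v,1)q^{\deg}\in\BF[[q]]$. We first recall an
argument of Zhu \cite{Z}. For homogeneous $a$, write $a[k]=a_{\deg a-1+k}$.
Cyclicity of the trace and the commutator formula give
\begin{equation*}
(1-q^k)\tr_Va[k]Y(v,1)q^{\deg}=\sum_{j\ge0}\binom{\deg a-1+k}{j}\psi(a_jv)=:c(k).
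\end{equation*}
In particular $c(0)=0$. So $g(u)=\sum_{k>0}c(k)u^{-k}$ is a rational function
with no pole other than $u=1$, and its expansion at $0$ is
$-\sum_{k<0}c(k)u^{-k}$. Hence $u^{\deg a}\tr_VY(a,u)Y(v,1)q^{\deg}$ differs by a
constant from $\sum_{n\in\BZ}g(q^nu)$. The latter is a rational function on the
Tate curve $E_q$ over $\BF((q))$, regular away from the origin. Expanding at
$u=1+t$ and using the residue theorem, we obtain
\begin{equation}\label{eq:zhu}
\Res_{t=0}\,f\omega\,(1+t)^{\deg a}\psi(Y(a,t)v)=0
\end{equation}
for every invariant differential $\omega$ and every function $f$ on $E_q$ that is
regular away from the origin.

The curve $E_q$ is defined over a subfield $K_0\subset\BF((q))$ that is finitely
generated over $\BF$. Choose $\omega\ne0$ and a local parameter $z$ at the origin
over $K_0$. Then $t=\rho(z)$, where $\rho$ is an isomorphism of formal groups
over $\BF((q))$. Set $\varphi=\psi\circ R(\rho)$. We claim that $\varphi(\tV)$
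lies in a finitely generated extension of $\BF$.

By Definition \ref{def:sf}(ii), there are $d_0\ge D$ and homogeneous
$b^1,\ldots,b^m\in J_{\le d_0}$ such that, for $d>d_0$, the space $\tV_{(d)}$ is
spanned by vectors in $C_2(\tV)$ and vectors $v_{-1}b^l$. By homogeneity, the
action of an element of $\CG$ on $\tV_{\le d_0}$ involves only its first $d_0+1$
coefficients. Let $K$ be generated over $K_0$ by these coefficients of $\rho$ and
by $\varphi(\tV_{\le d_0})$. We show that $\varphi(\tV_{(d)})\subset K$ by
induction on $d$.

By \eqref{eq:huang}, $R(\rho)^{-1}J$ spans a submodule, which $\varphi$ kills.
Since $R(\rho)^{-1}b^l$ is a nonzero multiple of $b^l$ plus terms of smaller
degree, with coefficients in $K$, we get $\varphi(v_{-1}b^l)\in K$. Next,
\eqref{eq:huang} turns \eqref{eq:zhu} into
\begin{equation*}
\Res_{z=0}\,f\omega\,\varphi\big(Y(R(\tilde\rho_z)^{-1}a,z)v\big)=0,\qquad
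\tilde\rho_z(\epsilon)=\frac{\rho_z(\epsilon)}{1+\rho(z)}
=\rho\big((z+\epsilon)\ominus z\big),
\end{equation*}
where $\ominus$ is subtraction in the formal group of $E_q$. The last expression
shows that $R(\tilde\rho_z)^{-1}a^i$ has coefficients in $K[[z]]$. For $n\ge2$,
take $f$ over $K_0$ with a pole of order exactly $n$. This gives
$\varphi(a^i_{-n}v)\in K$. The claim now follows from Lemma \ref{lem:span}(i).

Extend scalars to an algebraic closure of $\BF((q))$. The module $V$ remains
simple, since its form is nondegenerate, and $\psi(\1)\ne0$. So $R(\rho)^{-1}J$ is
the largest submodule of $\tV$ killed by $\varphi$. By the claim it is stable
under all field automorphisms over $K$. By Igusa's theorem, for each large $Q$
one of them sends $\rho$ to $\tau_Q\circ\rho$. Thus
$R(\tau_Q\circ\rho)^{-1}J=R(\rho)^{-1}J$, as required.
\end{proof}

\subsection{The weights $h_M$}

Call $\rho$ \emph{allowed} if $\rho\in B$, or if $\rho(t)=a\tau_Q(bt)$ with units
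$a,b$ and with $Q$ as in Proposition \ref{prop:tate}. If $\rho$ is allowed, then
so is $\rho_x$, because
\begin{equation}\label{eq:taux}
(\tau_Q)_x(t)=(1+x)^{1+Q}\,\tau_Q\big(t/(1+x)\big).
\end{equation}

\begin{lemma}\label{lem:RM}
Let $M$ be irreducible and let $\rho$ be allowed. There is a unique invertible
operator $R_M(\rho)$ on $M$ that satisfies \eqref{eq:huang} and is the identity
on $M_{(0)}$. These operators form a rational representation of $B$, and
$R_M(\tau_Q)-1$ lowers degrees by at least $Q-1$.
\end{lemma}

\begin{proof}
Set $R_M(at)=a^{\deg}$. Now let $\rho$ be defined over $\BF$, with $\rho'(0)=1$.
The mode $v^\rho_n$ of $M^\rho$ is $v_n$ plus operators of smaller degree. So
$M_{(0)}\subset\Omega(M^\rho)$, with unchanged action of $A(V)$. Moreover
$M^\rho$ has the same submodules as $M$, so it is simple.

Let $v_n$ act on $M^\rho[\epsilon,\epsilon^{-1}]$ as
$\epsilon^{\deg v_n}v^\rho_n$, and grade this module by powers of $\epsilon$. The
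submodule generated by a nonzero $u\in M_{(0)}$ has finite length by Proposition
\ref{prop:length}, and it maps onto $M^\rho$ under $\epsilon\mapsto1$. So $M^\rho$
is isomorphic, as an ungraded module, to an irreducible module. Comparing the
spaces $\Omega$ shows that $M^\rho\cong M$. The normalized isomorphism
$M\to M^\rho$ is
\begin{equation}\label{eq:RM}
R_M(\rho)\,v^1_{n_1}\cdots v^k_{n_k}u=(v^1)^\rho_{n_1}\cdots(v^k)^\rho_{n_k}u.
\end{equation}
The right side is polynomial in the coefficients of $\rho$, and the coefficient of
$t^{j+1}$ accompanies a drop of $j$ in degree. This gives the remaining
assertions.
\end{proof}

Define $e^{x\D}=\sum_jx^j\D^{(j)}$ on $M$ as the transpose of
$e^{xL_1}=R_{M'}(t/(1-xt))$. Then $e^{x\D}e^{z\D}=e^{(x+z)\D}$, and transposing
\eqref{eq:huang} gives
\begin{equation}\label{eq:transl}
e^{x\D}Y(v,z)e^{-x\D}=Y(v,z+x).
\end{equation}
For allowed $\rho$, the operators $R_M(\rho)e^{x\D}$ and
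$e^{\rho(x)\D}R_M(\rho_x)$ conjugate $Y(v,z)$ in the same way. By Schur's lemma,
\begin{equation}\label{eq:chi}
R_M(\rho)e^{x\D}=\chi^M_\rho(x)\,e^{\rho(x)\D}R_M(\rho_x),\qquad
\chi^M_\rho(x)=\langle R_M(\rho)e^{x\D}u,u'\rangle,
\end{equation}
where $u\in M_{(0)}$, $u'\in M'_{(0)}$ and $\langle u,u'\rangle=1$. It follows that
\begin{equation}\label{eq:cocycle}
\chi^M_\rho(x+z)=\chi^M_\rho(x)\chi^M_{\rho_x}(z),\qquad
\chi^M_{\rho\circ\gamma}(x)=\chi^M_\rho(\gamma(x))\chi^M_\gamma(x),
\end{equation}
the second for $\rho,\gamma\in B$. For $\rho=t/(1-yt)$, the series
$\chi^M_\rho(x)$ depends only on $xy$. By the second identity, it is a
multiplicative function of $1-xy$. The endomorphism ring of the formal
multiplicative group over $\BF$ is $\BZ_p$, and $\rho'(x)=(1-xy)^{-2}$. So the
following definition makes sense.

\begin{definition}
The \emph{conformal weight} of $M$ is the element $h_M\in\BZ_p$ such that
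$\chi^M_\rho(x)=(\rho'(x)/\rho'(0))^{h_M}$ for all $\rho\in B$.
\end{definition}

By \eqref{eq:chi}, we have $h_V=0$ and $h_{M'}=h_M$.

Let $M$, $X$, $Z$ be irreducible and let $\alpha\in\BZ_p$. A linear map
$\CY:M\otimes X\to z^\alpha Z((z))$ is an \emph{intertwining operator} if it
satisfies \eqref{eq:jacobi} and
\begin{equation}\label{eq:deriv}
\CY(e^{x\D}m,z)=\CY(m,z+x).
\end{equation}
It has \emph{exponent $\alpha$} if the component of $\CY(m,z)w$ in $Z_{(n)}$ is a
multiple of $z^{\alpha+n-\deg m-\deg w}$ for all $n$ and all homogeneous $m,w$. In
that case \eqref{eq:jacobi} says exactly that $\CY(\cdot,1)$ is an intertwining
map.

\begin{proposition}\label{prop:pure}
\begin{enumerate}[(i)]
\item If there is a nonzero intertwining operator of exponent $\alpha$, then
$\alpha=h_Z-h_M-h_X$.
\item If $0\to Z[d]\to E\to X\to0$ is a nonsplit exact sequence of graded
modules, then $d=h_Z-h_X$. Moreover, for $\rho=t/(1-yt)$ with $y\in\BF$, there is
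an operator $R_E(\rho)$ on $E$ that satisfies \eqref{eq:huang} and induces
$R_Z(\rho)$ and $R_X(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both parts together. In (i), let $H_\beta$ be the space of intertwining
operators of exponent $\beta\in\alpha+\BZ$. In (ii), take $M=V$, and let $H_\beta$
be the space of classes of extensions of $X$ by $Z[\beta]$, for $\beta\in\BZ$.
Such a class is represented by the off-diagonal part $\CY$ of the vertex operator
of the extension. This cocycle has exponent $\beta$, satisfies \eqref{eq:deriv},
and is determined up to a coboundary $fY_X-Y_Zf$.

We first show that $H=\bigoplus_\beta H_\beta$ is finite-dimensional. In (i),
suppose that $\sum_\beta\CY_\beta(\cdot,1)=0$. Then \eqref{eq:deriv} gives
$\sum_\beta(1+x)^\beta\CY_\beta(\cdot,1)=0$, so every $\CY_\beta$ vanishes. Hence
$H$ embeds in a space of blocks, and Lemma \ref{lem:finite} applies. In (ii), let
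$\Delta$ be the universal graded module generated by a vector of degree $0$ in
$\Omega(\Delta)$, and let $\Delta^1$ be the kernel of a surjection $\Delta\to X$.
For $\beta\ge0$ this surjection lifts to every extension of $X$ by $Z[\beta]$, so
$\Hom(\Delta^1,Z[\beta])$ maps onto $H_\beta$. By Proposition \ref{prop:length},
$\bigoplus_{\beta\ge0}H_\beta$ is finite-dimensional. For $\beta<0$, pass to
contragredient modules.

For allowed $\rho$ with $\rho'(0)=1$, and also for the series $\rho_x$, define
\begin{align*}
(S_\rho\CY)(m,z)&=\chi^M_\rho(z)\,R_Z(\rho)^{-1}\,
\CY(R_M(\rho_z)m,\rho(z))\,R_X(\rho),\\
(U_x\CY)(m,z)&=e^{-x\D}\,\CY(m,z+x)\,e^{x\D}.
\end{align*}
By \eqref{eq:transl} and the computation \eqref{eq:twist}, these operations
preserve \eqref{eq:jacobi} in case (i), and they preserve cocycles and
coboundaries in case (ii). By \eqref{eq:chi} and \eqref{eq:cocycle}, they preserve
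\eqref{eq:deriv} and satisfy
\begin{equation}\label{eq:US}
U_xS_\rho=\chi(x)\,S_{\rho_x}U_{\rho(x)},\qquad
\chi=\chi^M_\rho\chi^X_\rho/\chi^Z_\rho.
\end{equation}
Taking homogeneous components, we obtain operators on $H[[x]]$. We have
$U_x=\sum_kx^kU^{(k)}$ with $U^{(k)}H_\beta\subset H_{\beta-k}$. The operator
$S_{\rho_x}$ does not lower exponents, and its diagonal part on $H_\beta$ is
$\rho'(x)^\beta$.

Take $\rho=\tau_Q$. By Lemma \ref{lem:RM} and \eqref{eq:chi}, $S_\rho-1$ raises
exponents by at least $Q-1$. So $S_\rho=1$ on $H$ for large $Q$. Then $S_{\rho_x}$
acts on $H_\beta$ as $(1+x^Q)^\beta$, by \eqref{eq:taux}. For $0\ne\CY\in H_\beta$,
equation \eqref{eq:US} now reads
\begin{equation*}
x^kU^{(k)}\CY=\chi(x)(1+x^Q)^{\beta-k}\tau_Q(x)^kU^{(k)}\CY\qquad(k\in\BN).
\end{equation*}
The case $k=0$ gives $\chi(x)(1+x^Q)^\beta=1$. For $k>0$ we have
$(x+x^{Q+1})^k\ne\tau_Q(x)^k$, and hence $U^{(k)}\CY=0$. Thus $U_x=1$ on $H$.

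Now take $\rho=t/(1-yt)$. If $H_\beta\ne0$, the diagonal part of \eqref{eq:US}
gives $1=\rho'(x)^{h_M+h_X-h_Z+\beta}$. This proves the formulas for $\alpha$ and
$d$. In case (ii) we conclude that $H=H_d$. So each homogeneous component of
$S_\rho\CY-\CY$ is the coboundary of a map $f_j$ with
$f_j(X_{(n)})\subset Z_{(n-d-j)}$, where $j\ge1$. The sum $\sum_jf_j$ is finite on
each vector, and it gives the required isomorphism $E\to E^\rho$.
\end{proof}

Let $W$ be irreducible, or let $W$ be an extension $E$ as in (ii). Together with
the operators $a^{\deg}$, we now have operators $R_W(\rho)$ and $R_{W'}(\rho)$ for
all $\rho\in B(\BF)$. Use them to rewrite the block $\langle Y(v,1)w,w'\rangle$ in
the coordinate $1/(1-t)$. We obtain an intertwining map
$\Psi_W:W\otimes W'\to\overline V$, given by
\begin{equation}\label{eq:PsiW}
(\Psi_W(w\otimes w'),v)=\Big\langle Y((-1)^{\deg}v,1)
R_W\big(\tfrac{t}{1-t}\big)^{-1}w,\;R_{W'}\big(\tfrac{-t}{1-t}\big)^{-1}w'\Big\rangle.
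\end{equation}
For irreducible $M$, and for $u\in M_{(0)}$ and $u'\in M'_{(0)}$, we have
$\Psi_M(u\otimes u')_{(0)}=\langle u,u'\rangle\1$.

\section{Nonnegativity of conformal weights}\label{sec:4}

Here we study the differential equations satisfied by four-point blocks. This is
the only place where Definition \ref{def:sf}(iii) is used.

\subsection{Stratified bundles over a finite field}

Let $k$ be a finite field, and let $\CC$ be a $k(x)$-vector space of dimension
$r\ge1$. A \emph{stratification} of $\CC$ is an additive map
$\nabla=\sum_j\epsilon^j\nabla^{(j)}:\CC\to\CC[[\epsilon]]$ such that
\begin{equation*}
\nabla^{(0)}=1,\qquad\nabla(fs)=f(x+\epsilon)\nabla s,\qquad
\nabla^{(i)}\nabla^{(j)}=\binom{i+j}{i}\nabla^{(i+j)}.
\end{equation*}
Let $P\in\BP^1(\bar k)$, with local parameter $y=x-P$ or $y=1/x$. A
\emph{solution at $P$ of exponent $\alpha\in\BZ_p$} is a $k(x)$-linear map
$\psi:\CC\to y^\alpha\bar k((y))$ with $\psi\nabla^{(j)}=\partial_x^{(j)}\psi$ for
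all $j$.

\begin{lemma}\label{lem:strat}
Fix a basis $s_1,\ldots,s_r$ of $\CC$. Suppose that at each $P$ there are
solutions $\psi_{P,1},\ldots,\psi_{P,r}$, of exponents $\alpha_{P,i}$, such that
the matrix $(\psi_{P,i}(s_j))$ is nonsingular. Suppose that $\alpha_{P,i}=0$ for
$P\ne0,1,\infty$, and that this matrix lies in $GL_r(\bar k[[y]])$ for almost all
$P$.
\begin{enumerate}[(i)]
\item The sum of all the $\alpha_{P,i}$ is an integer.
\item Assume that all the $\alpha_{P,i}$ are rational. For $0\ne s\in\CC$, set
$\ord_Ps=\min_i\ord_y\psi_{P,i}(s)$. Then $\sum_P\ord_Ps\le0$. If $\ord_Ps\ge0$
for all $P$, then $\nabla^{(1)}s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Passing to the top exterior power, we may assume that $r=1$. Then
$\sum_P\ord_y\psi_{P,1}(s)\in\BZ_p$ does not depend on $s\ne0$. By Cartier descent,
for each $n$ there is a nonzero $s$ killed by $\nabla^{(j)}$ for $0<j<p^n$. For
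this $s$, every term of the sum is divisible by $p^n$. So the sum is $0$, and (i)
follows.

(ii) Let $N$ be a common denominator of the exponents, prime to $p$. Let $C$ be
the Fermat curve with function field $k(x^{1/N},(1-x)^{1/N})$. It covers $\BP^1$
with degree $N^2$, and it is ramified only over $0,1,\infty$, with index $N$. So
all the solutions become Laurent series on $C$. The elements of
$\CC\otimes\bar k(C)$ on which they are regular form a vector bundle $\CE$ on $C$,
stable under all differential operators. After enlarging $k$, we may assume that
$\CE$ is defined over $k$.

Let $F$ be the absolute Frobenius of $C$. By Cartier descent (see
\cite[Theorem 1.3]{Gi}), there are bundles $\CE_n$ on $C$ over $k$ with
$\CE_0=\CE$, $\CE_1=\ker\nabla^{(1)}$ and $F^*\CE_{n+1}\cong\CE_n$. They all have
degree $0$. A subbundle of positive degree in $\CE_n$ gives one of degree at least
$p^n$ in $\CE$, so $\CE_n$ is semistable for large $n$. A curve over a finite field
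carries only finitely many semistable bundles of given rank and degree. Hence
$\CE_n\cong\CE_{n+m}$ for some $n$ and some $m>0$. Pulling back, we get
\begin{equation*}
\CE_m\cong\CE\cong(F^m)^*\CE.
\end{equation*}
By the second isomorphism, $\CE$ has no line subbundle of positive degree. The
line subbundle generated by $s$ has degree $N^2\sum_P\ord_Ps$, which proves the
inequality. By the first isomorphism, the inclusions of finite sets
$H^0(\CE_m)\subset H^0(\CE_1)\subset H^0(\CE)$ are equalities. This proves the last
assertion.
\end{proof}

\subsection{Four-point coinvariants}

Since $\dim A(V)<\infty$, all irreducible modules are defined over one finite
field $k$. By \eqref{eq:RM}, so are the operators $\D^{(j)}$ on them. In this
subsection we may therefore assume that $\BF=\bar k$.

For an irreducible module $M$, form $\CC=\CC(M,M',M,M')$ over $k(x)$, with the
coordinates $(t-x,\,t,\,t-1,\,1/t)$. Set
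\begin{equation*}
\nabla\big(f(x)[m\otimes w_0\otimes w_1\otimes w_\infty]\big)
=f(x+\epsilon)[e^{\epsilon\D}m\otimes w_0\otimes w_1\otimes w_\infty].
\end{equation*}
By \eqref{eq:transl}, this sends the relations given by a section $\eta(t,x)$ to
relations given by $\eta(t,x+\epsilon)$. So $\nabla$ is a stratification of $\CC$.
A \emph{top class} is the class of a tensor product of four vectors of degree $0$.

Compose the map $\Phi$ attached to $\Psi_M$ with the three-point block for
$(V,M,M')$. For $u_1\in M_{(0)}$ and $u_1'\in M'_{(0)}$, the result sends
\begin{equation}\label{eq:vacblock}
[w\,|\,u_1\otimes u_1']\mapsto\sum_{n\ge0}x^n
\big\langle Y(\Psi_M(w)_{(n)},-1)u_1,u_1'\big\rangle.
\end{equation}
On the top class $[u\otimes u'\otimes u_1\otimes u_1']$, the constant term is
$\langle u,u'\rangle\langle u_1,u_1'\rangle$. So nonzero top classes exist.

\begin{lemma}\label{lem:exponents}
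The space $\CC$ satisfies the hypotheses of Lemma \ref{lem:strat}. The exponents
at $0$ and $1$ have the form $h_Z-2h_M$, and those at $\infty$ have the form $h_Z$,
with $Z$ irreducible. For each top class $s$ and all $P$ and $i$, we have
$\psi_{P,i}(s)\in y^{\alpha_{P,i}}\bar k[[y]]$.
\end{lemma}

\begin{proof}
The reductions in Lemma \ref{lem:finite} have coefficients in
$k[x,x^{-1},(x-1)^{-1}]$. So the classes of tensors span a finitely generated
$\nabla$-stable module over this ring. At $P\ne0,1,\infty$, its completion has a
horizontal basis, given by Taylor's formula $s\mapsto\sum_j(-y)^j\nabla^{(j)}s$.
The dual basis consists of solutions with the required properties.

Let $P=0$. The lattice $\Lambda$ of Lemma \ref{lem:collide} is stable under the
operators $x^j\nabla^{(j)}$. These satisfy the same relations as the functions
$\alpha\mapsto\binom\alpha j$, which span the locally constant $\BF_p$-valued
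functions on $\BZ_p$. So they are simultaneously diagonalizable on every
$\Lambda/x^n\Lambda$. Hence $\Lambda$ has a basis $e_1,\ldots,e_r$ with
$x^j\nabla^{(j)}e_i=\binom{\alpha_i}{j}e_i$ and $\alpha_i\in\BZ_p$ (cf.\ \cite{Gi}).
Define solutions by $\psi_{0,i}(e_j)=\delta_{ij}x^{\alpha_i}$. Top classes lie in
$\Lambda$, so it remains to determine $\alpha=\alpha_i$. Write
\begin{equation*}
\psi_{0,i}[w\,|\,\bw]=\sum_{e\ge0}\lambda_{e,\bw}(w)x^{\alpha+e}
\qquad(w\in M\otimes M').
\end{equation*}
By Lemma \ref{lem:collide}(i) and \eqref{eq:rel1}, the $\lambda_{e,\bw}$ span a
graded submodule $W$ of $T(M,M')'$, and $W_{(0)}\ne0$. Since $\psi_{0,i}$ is a
solution, each $\lambda\in W_{(e)}$ satisfies
\begin{equation}\label{eq:lambda}
\lambda(\D^{(j)}m\otimes w_0)
=\binom{\alpha+e-\deg m-\deg w_0}{j}\lambda(m\otimes w_0).
\end{equation}
A nonzero vector of $W_{(0)}$ generates a module of finite length, which has a
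composition factor $Z$ of lowest degree $0$. By Proposition \ref{prop:pure}(ii),
this module is a direct sum according to the values of $h_X-d$ on its composition
factors $X[d]$. So $W$ has an irreducible submodule $X[d]$ with $h_X-d=h_Z$. The
dual surjection $T(M,M')\to X'[d]$ gives a nonzero intertwining map, by Lemma
\ref{lem:T}. By \eqref{eq:lambda}, it comes from an intertwining operator of
exponent $\alpha+d$. Proposition \ref{prop:pure}(i) gives $\alpha+d=h_X-2h_M$, that
is, $\alpha=h_Z-2h_M$. The point $P=1$ is treated in the same way, with $t-1$ in
place of $t$.

For $P=\infty$, let $\gamma(t)=1/t$ and $y=1/x$. Define $\widetilde\CC$ in the same
way as $\CC$, but with the first module placed at $1/t-y=\gamma_x(t-x)$ and with
the stratification in the variable $y$. The previous paragraph gives solutions
$\tilde\psi$ of $\widetilde\CC$ at $y=0$, with exponents of the form $h_Z-2h_M$. The
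operator $R_M(\gamma_x)$ induces an isomorphism $\CC\to\widetilde\CC$ that fixes
top classes. Since $\chi^M_{\gamma_x}(\epsilon)=(1+\epsilon/x)^{-2h_M}$, equation
\eqref{eq:chi} shows that the maps $y^{2h_M}\tilde\psi\circ R_M(\gamma_x)$ are
solutions of $\CC$. They have the required properties.
\end{proof}

We can now prove the main theorem of this section.

\begin{theorem}\label{th:positive}
The conformal weight of every irreducible $V$-module is a nonnegative rational
number. If $h_M=0$, then $\nabla^{(1)}$ kills all top classes in $\CC(M,M',M,M')$.
\end{theorem}

\begin{proof}
Let $r=\dim\CC\ge1$. By Lemmas \ref{lem:strat}(i) and \ref{lem:exponents}, there
are irreducible modules $Z_1,\ldots,Z_{3r}$ with
\begin{equation*}
4rh_M\equiv h_{Z_1}+\cdots+h_{Z_{3r}}\pmod{\BZ}.
\end{equation*}
Let $\mu:\BQ_p\to\BQ$ be $\BQ$-linear with $\mu(1)=0$, and choose $M$ with
$|\mu(h_M)|$ maximal. Then $4r|\mu(h_M)|\le3r|\mu(h_M)|$. So every such $\mu$ kills
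all the weights, and the weights are rational.

Now choose $M$ with $h=h_M$ minimal. A nonzero top class has order at least $-h$
at $0$ and at $1$, at least $h$ at $\infty$, and at least $0$ elsewhere. Lemma
\ref{lem:strat}(ii) gives $-h\le0$. If $h_M=0$, then $h_M$ is minimal and all these
orders are nonnegative, so the last assertion also follows from Lemma
\ref{lem:strat}(ii).
\end{proof}

\section{A criterion for rationality}\label{sec:5}

This section proves that rationality is equivalent to the following condition.
\begin{enumerate}
\item[(V)] Every exact sequence $0\to Z[d]\to E\to V\to0$ of graded $V$-modules,
with $Z$ irreducible and $d\ge0$, splits.
\end{enumerate}
Such a sequence splits exactly when $\1$ has a vacuum-like preimage in $E_{(0)}$.

\begin{lemma}\label{lem:inj}
Let $X$ be irreducible. Suppose that every exact sequence
$0\to X\to E\to Z[d]\to0$, with $Z$ irreducible and $d\in\BZ$, splits. Then $X$ is
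a direct summand of every graded module $W$ containing it.
\end{lemma}

\begin{proof}
Let $W^1\subset W$ be a graded submodule that is maximal subject to $W^1\cap X=0$.
If $W/(X+W^1)\ne0$, it has an irreducible graded submodule, by Proposition
\ref{prop:length} applied to a vector of lowest degree. This submodule lifts to
$W/W^1$, which contradicts maximality.
\end{proof}

\begin{lemma}\label{lem:proj}
If $V$ satisfies {\normalfont(V)}, then every $V[d]$ is injective and projective
among graded modules with finite-dimensional homogeneous subspaces.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:pure} and Theorem \ref{th:positive}, a nonsplit sequence
\eqref{eq:vac} with $d\in\BZ$ has $d=h_Z\ge0$. So there is none. Now take
contragredient modules and apply Lemma \ref{lem:inj}. This gives injectivity, and
projectivity follows by duality.
\end{proof}

\begin{lemma}\label{lem:key}
Assume {\normalfont(V)}. Let $0\to Z[e]\to E\xrightarrow{\pi}M\to0$ be nonsplit,
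with $M$ and $Z$ irreducible, and let $\iota:M'\to E'$ be the transpose of $\pi$.
There is a linear map $\tilde\xi:V\to\widehat T(E,M')$, commuting with all modes,
such that $\xi=(\pi\otimes1)\tilde\xi$ satisfies
\begin{equation*}
\Psi_M\,\xi=1\qquad\text{and}\qquad(1\otimes\iota)\,\xi=0\text{ in }\widehat T(M,E').
\end{equation*}
\end{lemma}

\begin{proof}
Set $\Psi=\Psi_M(\pi\otimes1)$. For each $d\ge0$, Lemma \ref{lem:T} turns $\Psi$
into a surjection $T(E,M')\to V[d]$, which splits by Lemma \ref{lem:proj}. So the
vacuum-like vectors $w\in T(E,M')_{(d)}$ with $\Psi(w)_{(0)}=\1$ form a nonempty
affine space of finite dimension. As $d$ varies, these spaces form an inverse
system, whose limit is therefore nonempty. Take $w\in\widehat T(E,M')$ in the limit
and set $\tilde\xi(v)=v_{-1}w$. The homogeneous components of $\Psi(w)$ are
vacuum-like vectors of $V$, so $\Psi(w)=\1$. Hence $\Psi_M\xi=1$.

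Suppose that $(1\otimes\iota)\xi\ne0$. Then $(1\otimes\iota)\xi(\1)$ has a nonzero
image in some $T(M,E')_{(d)}$. This image generates a copy of $V[d]$, which is a
direct summand by Lemma \ref{lem:proj}. The retraction gives an intertwining map
$\Psi':M\otimes E'\to\overline V$ such that $(\Psi'(\cdot),\1)$ is nonzero on
$M\otimes M'$. Sections that are regular at infinity kill the vector $\1$ placed
there. So $(\Psi'(\cdot),\1)$ is a block for $(M,E')$ at $(t-1,t)$. Using $R_M$ and
$R_{E'}$, change these coordinates to $(1-t)/t$ and $t/(1-t)$. We obtain an
invariant pairing of $M$ with $E'$ that is nonzero on $M\otimes M'$. One of its
homogeneous components is a homomorphism $E'\to M'$ that is nonzero on $M'$. So
$\iota$ splits, a contradiction.
\end{proof}

\begin{theorem}\label{th:criterion}
A strongly finite vertex algebra $V$ over $\BF$ is rational if and only if it
satisfies {\normalfont(V)}.
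\end{theorem}

\begin{proof}
Rationality clearly implies (V). Assume (V), and suppose that there is a nonsplit
sequence as in Lemma \ref{lem:key}. By \eqref{eq:PsiW},
\begin{equation}\label{eq:compat}
\Psi_E(1\otimes\iota)=\Psi_M(\pi\otimes1)\quad\text{on }E\otimes M'.
\end{equation}

Let $K=\BF(y_1,\ldots,y_n,z_1,\ldots,z_n)$. Place $M$ at each $t-z_i$, place $M'$
at each $t-y_i$, and place $V$ at $1/t$. Let $\CC_n$ be the space of coinvariants.
By Lemma \ref{lem:finite}, $\dim_K\CC_n\le b^n$ for a constant $b$.

For a permutation $\sigma$ of $\{1,\ldots,n\}$, embed $K$ in
\begin{equation*}
K_\sigma=\BF(y_1,\ldots,y_n)((x_n))\cdots((x_1))\qquad\text{by}\qquad
z_{\sigma(i)}=y_i+x_i.
\end{equation*}
Apply Lemma \ref{lem:collide}(ii), with $\Psi_M$, to the pairs
$(z_{\sigma(i)},y_i)$ for $i=1,\ldots,n$ in turn. Then apply the block
$(Y(v^1,y_1)\cdots Y(v^n,y_n)\1,v)$. This gives a linear functional $\Phi_\sigma$ on
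$K_\sigma\otimes_K\CC_n$. In the other direction, start from the class of
$\1\otimes\cdots\otimes\1$ and apply Lemma \ref{lem:collide}(iii), with $\xi$, for
$i=n,\ldots,1$. This gives a vector $\xi_\sigma\in K_\sigma\otimes_K\CC_n$ with
$\Phi_\sigma(\xi_\sigma)=1$.

Embed all the $K_\sigma$ over $K$ in one field, in any way, and extend scalars to
this field. We claim that
\begin{equation}\label{eq:orth}
\Phi_\sigma(\xi_{\sigma'})=0\quad\text{for }\sigma\ne\sigma'.
\end{equation}
Choose $i$ with $\sigma(i)\ne\sigma'(i)$, and let $j\ne i$ satisfy
$\sigma'(j)=\sigma(i)$. Write $\CC_n(X_1,X_0)$ for the coinvariants in which the
modules at $z_{\sigma(i)}$ and $y_i$ are replaced by $X_1$ and $X_0$. There are maps
\begin{equation*}
\CC_n\xleftarrow{\;\pi\;}\CC_n(E,M')\xrightarrow{\;\iota\;}\CC_n(E,E').
\end{equation*}
Using $\Psi_E$ for the $i$th pair of $\sigma$, we obtain a functional
$\Phi^E_\sigma$ on $\CC_n(E,E')$. By \eqref{eq:compat},
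$\Phi^E_\sigma\iota=\Phi_\sigma\pi$. Using $\tilde\xi$ for the $j$th pair of
$\sigma'$, we obtain a vector $\tilde\xi_{\sigma'}\in\CC_n(E,M')$ with
$\pi\tilde\xi_{\sigma'}=\xi_{\sigma'}$. The $i$th pair of $\sigma'$ is still created
by $\xi$, and $(1\otimes\iota)\xi=0$. Hence $\iota\tilde\xi_{\sigma'}=0$, and
\begin{equation*}
\Phi_\sigma(\xi_{\sigma'})=\Phi_\sigma(\pi\tilde\xi_{\sigma'})
=\Phi^E_\sigma(\iota\tilde\xi_{\sigma'})=0.
\end{equation*}
This proves \eqref{eq:orth}. So the vectors $\xi_\sigma$ are linearly independent,
and $n!\le b^n$ for all $n$. This is impossible.

Thus all extensions between irreducible graded modules split. By Lemma
\ref{lem:inj} and Proposition \ref{prop:length}, every nonzero graded module has an
irreducible direct summand. Let $W$ be an $\BN$-graded module generated by one
vector of degree $m$. Then $\dim\Hom(W,Z[d])\le\dim Z_{(m-d)}$ for irreducible $Z$.
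Since there are finitely many $Z$, only a bounded number of irreducible summands
can be split off from $W$. So $W$ is completely reducible. Every $\BN$-graded
module is a sum of such submodules, and therefore $V$ is rational.
\end{proof}

\begin{remark}
Condition (V) is automatic for $d\ge D$, because the nonnegative modes of the $a^i$
have degree less than $D$. If $A(V)$ is semisimple, it also holds for $d=0$. For
strongly finite $V$, Griffin's question on McRae's criterion is thus reduced to the
sequences \eqref{eq:vac} with $0<d<D$. We do not settle that question in general,
and we know no strongly finite $V$ for which (V) fails.
\end{remark}

\section{Affine and Virasoro vertex algebras, and reduction modulo $p$}\label{sec:6}

We now verify (V) for the three families described in the introduction.

\subsection{The vertex algebras $L_{\hat\fg}(\ell,0)$ and $L_{\Vir}(c,0)$}

Let $\fg$ be a finite-dimensional restricted Lie algebra with a nondegenerate
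symmetric invariant form. Let $\tV$ be the universal affine vertex algebra
$V_{\hat\fg}(\ell,0)$ or the universal Virasoro vertex algebra $V_{\Vir}(c,0)$ (see
\cite{JLM}). The group $\CG$ acts on the completed affine and Virasoro Lie algebras
by the usual formulas, which are defined over $\BZ[\frac12]$:
\begin{equation*}
a(x)\mapsto\rho'(x)a(\rho(x)),\qquad
L(x)\mapsto\rho'(x)^2L(\rho(x))+\frac c2
\bigg(\frac{\partial^{(3)}\rho}{\rho'}
-\Big(\frac{\partial^{(2)}\rho}{\rho'}\Big)^2\bigg).
\end{equation*}
This action preserves the subalgebra of nonnegative modes of the generating fields,
so it induces an action on $\tV$. Formula \eqref{eq:huang} holds for the generators
by construction, and the computation \eqref{eq:twist} extends it to all of $\tV$.
Condition (i) of Definition \ref{def:sf} holds by \cite{LM2}, and the simple
quotient is $C_2$-cofinite by \cite{JLM}. So $L_{\hat\fg}(\ell,0)$ and
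$L_{\Vir}(c,0)$ are strongly finite whenever their data are defined over a finite
field.

\begin{theorem}\label{th:affine}
Let $\fg$ be a finite-dimensional simple restricted Lie algebra over $\BF$ with a
nondegenerate symmetric invariant form, both defined over $\overline{\BF}_p$. Then
$L_{\hat\fg}(\ell,0)$ is rational for every $\ell\in\overline{\BF}_p$.
\end{theorem}

\begin{proof}
Let $V=L_{\hat\fg}(\ell,0)$. If $\ell=0$ then $V=\BF\1$, so assume that $\ell\ne0$.
Then $V_{(1)}=\fg$.

We first show that $\fg$ acts trivially on $M_{(0)}$ whenever $M$ is irreducible
and $h_M=0$. Let $u\in M_{(0)}$ and $u'\in M'_{(0)}$, and set
$w=\D^{(1)}u\otimes u'$. By Theorem \ref{th:positive}, the series
\eqref{eq:vacblock} vanishes for this $w$. Its first two coefficients show that
$\Psi_M(w)_{(0)}=0$ and that $b=\Psi_M(w)_{(1)}\in\fg$ acts trivially on $M_{(0)}$.
For $a\in\fg$, the section $a\otimes t\,dt$ sends $w$ to
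$\D^{(1)}a_0u\otimes u'+a_0u\otimes u'$. Applying $\Psi_M$ and taking the component
of degree $0$, we get
\begin{equation*}
a_1b=\langle a_0u,u'\rangle\1.
\end{equation*}
If $\fg$ acted nontrivially on $M_{(0)}$, it would act faithfully. Then $b=0$, and
so $\langle a_0u,u'\rangle=0$ for all $a$, $u$ and $u'$, a contradiction.

Now suppose that a sequence as in (V) does not split, and let $\phi\in E_{(0)}$ be
a preimage of $\1$. If $d>0$, then $E_{(0)}\cong V_{(0)}$ is a trivial
$\fg$-module. If $d=0$, then $h_Z=0$ by Proposition \ref{prop:pure}. So $E_{(0)}$ is
an extension of trivial $\fg$-modules, and it is trivial because $\fg=[\fg,\fg]$.
In both cases $\phi$ is vacuum-like, a contradiction. Theorem \ref{th:criterion}
completes the proof.
\end{proof}

Theorem \ref{th:affine} applies, at all levels in $\overline{\BF}_p$, to the simple
Lie algebras of type ADE and to the algebras $\mathfrak{psl}(n+1,\BF)$ with
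$p\mid n+1$ that appear in \cite{MZ}. It also applies to the types $B_n$, $C_n$ and
$F_4$, and to $G_2$ for $p>3$.

\begin{theorem}\label{th:vir}
The vertex algebra $L_{\Vir}(c,0)$ is rational for every $c\in\overline{\BF}_p$.
\end{theorem}

\begin{proof}
Let $V=L_{\Vir}(c,0)$. The vector $L(-2)^p\1$ vanishes in $V$, and its modes are
the operators $L(n)^p-L(n)^{[p]}$ (see \cite[Section 3]{JLM}). So $L(0)^p=L(0)$ and
$L(-1)^p=0$ on every $V$-module.

Suppose that a sequence as in (V) does not split. Since $L(0)$ is semisimple, $\1$
has a preimage $\phi\in E_{(0)}$ with $L(n)\phi=0$ for $n\ge0$. As $\phi$ is not
vacuum-like, $L(-1)\phi$ is a nonzero vector of $\Omega(Z)$. Hence $d=1$,
$E_{(0)}=\BF\phi$ and $E_{(1)}=\BF L(-1)\phi$.

In the sequence $0\to V\to E'\to Z'[1]\to0$, let $b\in E'_{(1)}$ be dual to
$L(-1)\phi$. Then $L(1)b=\1$ and $L(0)b=b$. We have $Z'\cong Z$, because $L(0)$ has
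the same eigenvalue on their lowest spaces. Moreover $L(-1)^{p-1}$ kills $Z_{(0)}$,
since $L(-1)^p\phi=0$. Therefore
\begin{equation}\label{eq:inV}
L(-1)^{p-1}b\in V_{(p)}.
\end{equation}
Let $S=R_{E'}(t/(1-t))$, and set $\lambda(w)=\langle\phi,Sw\rangle$ for $w\in E'$. By
\eqref{eq:huang},
\begin{equation*}
S^{-1}L(0)S=L(0)-L(1),\qquad S^{-1}L(-1)S=L(-1)-2L(0)+L(1).
\end{equation*}
The functional $\langle\phi,\cdot\rangle$ kills the images of $L(0)$ and $L(-1)$. So
$\lambda L(-1)=\lambda L(0)=\lambda L(1)$. This gives $\lambda(b)=\lambda(\1)=1$, and
then $\lambda(L(-1)^{p-1}b)=(p-1)!\ne0$. But $\lambda$ vanishes on $V_{(p)}$, because
$L_1^{(p)}V_{(p)}=0$. This contradicts \eqref{eq:inV}. So (V) holds, and Theorem
\ref{th:criterion} applies.
\end{proof}

\subsection{Reductions of strongly rational vertex operator algebras}

A vertex operator algebra $\BV$ over $\BC$ is \emph{strongly rational} if it is
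simple, self-dual, rational, $C_2$-cofinite and of CFT type. Let $\CO\subset\BC$ be
a finitely generated subring. A \emph{finitely generated $\CO$-form} of $\BV$ is a
finitely generated graded vertex $\CO$-subalgebra $\BV_\CO$ that contains a nonzero
$\CO$-multiple of the conformal vector and satisfies $\BV_\CO\otimes_\CO\BC=\BV$.

\begin{theorem}\label{th:reduction}
Let $\BV_\CO$ be a finitely generated $\CO$-form of a strongly rational vertex
operator algebra. There is a nonzero $f\in\CO$ such that, for every prime $p$ and
every homomorphism $\CO[f^{-1}]\to\overline{\BF}_p$, the simple graded quotient of
$\BV_\CO\otimes_\CO\overline{\BF}_p$ is rational. In particular, if $\CO=\BZ$, this
holds for all but finitely many $p$.
\end{theorem}

\begin{proof}
Choose $D$ so that $\BV_{(n)}\subset C_2(\BV)$ for $n>D$ and $\BV_\CO$ is generated
in degrees at most $D$. Let $a^1,\ldots,a^s\in\BV_\CO$ be a homogeneous basis of
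$\BV_{(1)}\oplus\cdots\oplus\BV_{(D)}$. The monomials in the negative modes of the
$a^i$, applied to $\1$, span $\BV$. Let $P$ be their $\CO$-span. After inverting
$2$ and one more element of $\CO$, we may assume the following:
\begin{enumerate}[(1)]
\item $P$ contains the generators of $\BV_\CO$ and the vectors $a^i_na^j$ with
$n\ge0$;
\item $(a^i_{-1})^{D+1}\1\in C_2(\BV_\CO)$ for all $i$;
\item the action of $\CG$ given by the Virasoro algebra preserves the $\CO$-span of
$\1,a^1,\ldots,a^s$.
\end{enumerate}
By (1), the commutator and iterate formulas, and induction on the sum of the degrees
of the $a^i$ involved, $P$ is stable under all modes of the $a^i$. So $P=\BV_\CO$. By
(3) and \eqref{eq:huang}, which holds over $\BC$ (see \cite{H,FBZ}), $\BV_\CO$ is
$\CG$-stable. Self-duality gives $L(1)\BV_{(1)}=0$. Together with (2), this shows
that the simple graded quotient of every reduction is strongly finite.

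Suppose that no $f$ has the stated property. List the nonzero elements of $\CO$ as
$f_1,f_2,\ldots$. For each $m$ there is a homomorphism
$\CO\to\overline{\BF}_{p_m}$, not killing $f_1\cdots f_m$, for which the simple
quotient $V_m$ is not rational. By Theorem \ref{th:criterion}, there is a nonsplit
surjection $E_m\to V_m$ of $\BN$-graded $V_m$-modules.

Fix a nonprincipal ultrafilter on the positive integers. The ultraproduct of the
fields $\overline{\BF}_{p_m}$ is algebraically closed, contains $\CO$, and has the
cardinality of the continuum. So it is isomorphic to $\BC$ over $\CO$. Take the
ultraproducts of the $E_m$ and of the $V_m$ in each degree. On homogeneous vectors
of given degrees, each component of the Jacobi identity has a bounded number of
terms. Hence we obtain a surjection of $\BN$-graded $\BV$-modules, which splits
because $\BV$ is rational. So the class of $(\1)_m$ has a vacuum-like preimage
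$(\phi_m)_m$, which we may take of degree $0$. For some $m$, the vector $\phi_m$
maps to $\1$ and satisfies the finitely many equations $a^i_n\phi_m=0$ with
$0\le n<D$. Then $\phi_m$ is vacuum-like and $E_m\to V_m$ splits, a contradiction.
\end{proof}

\end{document}
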